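\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
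\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\df}{def}

\title[Positivity of Generalized Multiplicities]{On the Positivity of Generalized Multiplicities and a Cowsik--Nori Theorem for Symbolic Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a $d$-dimensional regular local ring containing a field and let $I$ be a radical ideal with $r=\dim S/I\geq 2$. We prove that either $I$ is a complete intersection, or the total length of the modules $H^j_\fm(S/I^n)$, $0<j<r$, is at least a positive constant times $n^d$ for all large $n$. Thus the higher $\epsilon$-multiplicities of Dao and Monta\~no vanish simultaneously only for complete intersections. The same bound holds for the symbolic powers of any unmixed ideal that is a complete intersection in codimension one. In particular, if $S/I$ is normal and $S/I^{(n)}$ is Cohen--Macaulay for infinitely many $n$, then $I$ is a complete intersection. As an application, the degree of a smooth complex projective variety is at least the product of the normalized Harder--Narasimhan slopes of its normal bundle, with equality exactly for complete intersections.
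\end{abstract}

\maketitle

\section{Introduction}

Let $(S,\fm)$ be a $d$-dimensional regular local ring containing a field, let $I$ be a nonzero proper ideal, and put $r=\dim S/I$. Homogeneous ideals of a polynomial ring are covered by localizing at the irrelevant ideal. If $I$ is a complete intersection, then $H^j_\fm(S/I^n)=0$ for all $n$ and all $j<r$. We prove a strong converse, which says that the generalized multiplicities $\epsilon^j_+(I)$ of Definition \ref{defn_eps} detect complete intersections. Lengths are allowed to be infinite in the statements below.

\begin{theorem}[Theorem \ref{ordinary}]\label{main1}
Suppose that $I$ is generically a complete intersection, that $\depth S/I>0$ and that $r\geq 2$. For example, $I$ can be any radical ideal with $r\geq2$.
\begin{enumerate}
\item If $I$ is not a complete intersection, then
$$\liminf_{n\to\infty}\frac{1}{n^d}\sum_{j=1}^{r-1}\ell(H^j_\fm(S/I^n))>0.$$
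\item The ideal $I$ is a complete intersection if and only if $\epsilon^j_+(I)=0$ for all $0<j<r$.
\end{enumerate}
\end{theorem}

The index $j=0$ does not appear here, so the theorem is really about saturated powers. We deduce it from a result on the symbolic powers $I^{(n)}$. An unmixed ideal $I$ of height $c$ is a \emph{complete intersection in codimension one} if $I_\fp$ is generated by $c$ elements for every prime $\fp\supseteq I$ of height at most $c+1$. This holds whenever $S/I$ is normal.

\begin{theorem}[Theorem \ref{symbolic}]\label{main2}
Let $I$ be unmixed of height $c$ and a complete intersection in codimension one. If $I$ is not a complete intersection, then there are constants $\gamma,\gamma'>0$ with the following properties.
\begin{enumerate}
\item For every $n\geq1$ and every regular sequence $F_1,\dots,F_c$ in $I^{(n)}$,
$$e(S/(F_1,\dots,F_c))\geq (e(S/I)+\gamma)\,n^c.$$
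\item For all $n\gg0$ and every ideal $\fa$ with $I^n\subseteq\fa\subseteq I^{(n)}$,
$$\sum_{j=1}^{r-1}\ell(H^j_\fm(S/\fa))\geq\gamma' n^d.$$
\end{enumerate}
In particular, $S/I^{(n)}$ is Cohen--Macaulay for only finitely many $n$.
\end{theorem}

With $\gamma=0$, part (1) follows from the associativity formula. Its content is that $c$ hypersurfaces vanishing to order $n$ along $V(I)$ always cut out a definite proportion more than they are forced to. Theorem \ref{main1} also has a consequence in which no local cohomology appears.

\begin{theorem}[Theorem \ref{degree}]\label{main3}
Let $Y\subsetneq\PP^N_{\mathbb C}$ be a smooth variety of positive dimension and codimension $c$. Let $a_1,\dots,a_c$ be the Harder--Narasimhan slopes of its normal bundle, normalized so that $\cO_Y(1)$ has slope $1$. Then
$$\deg Y\geq a_1\cdots a_c,$$
and equality holds if and only if $Y$ is a complete intersection.
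\end{theorem}

We now describe the background, starting with the multiplicities.

\begin{defn}[see \cite{DM,Li}]\label{defn_eps}
For $j\geq 0$ put
$$\epsilon^j_+(I)=\limsup_{n\to\infty}\frac{d!\,\ell(H^j_\fm(S/I^n))}{n^d},\qquad
\epsilon^j_-(I)=\liminf_{n\to\infty}\frac{d!\,\ell(H^j_\fm(S/I^n))}{n^d}.$$
When the two agree and are finite, their value is denoted by $\epsilon^j(I)$.
\end{defn}

For $j=0$ the limit exists by a theorem of Cutkosky \cite{Cu}, and Ulrich and Validashti \cite{UV} showed that it is positive exactly when $I$ has analytic spread $d$. Dao and Monta\~no introduced the higher multiplicities and asked when they are positive \cite[Question 1.1(3)]{DM}. They found two sufficient conditions.

\begin{theorem}[see {\cite[Theorems D and E]{DM}}]\label{DMthm}
We have $\epsilon^j_-(I)>0$ in the following cases.
\begin{enumerate}
\item $S$ has characteristic $p>0$, the ring $S/I$ is $F$-pure, and $H^j_\fm(S/I)\neq0$.
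\item $S$ is a polynomial ring over a field of characteristic zero, $I$ is a homogeneous prime, $Y=\Proj S/I$ is a local complete intersection, $j<\operatorname{codim}(\operatorname{Sing}Y)$, and $H^{d-j}_I(S)\neq0$.
\end{enumerate}
\end{theorem}

The first condition gives nothing for $j<r$ when $S/I$ is Cohen--Macaulay. The second gives nothing for $j=1$, because $H^{d-1}_I(S)=0$ when $Y$ is geometrically connected of positive dimension. Kenkel \cite{Ke} and Li \cite{Li} computed examples that lie outside both conditions. For the maximal minors of a generic $a\times b$ matrix over $\mathbb C$ with $a>b$, Li showed that $\epsilon^{b^2-1}(I)$ is the degree of the Grassmannian $G(b,a+b)$, and obtained a similar formula for sub-maximal Pfaffians. Theorem \ref{main1} shows that the positivity in these examples is a general phenomenon. It answers the question of Dao and Monta\~no for radical ideals when $r=2$, and for the sum over $0<j<r$ in every dimension. For $r\geq3$ it does not say which index contributes.

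The last assertion of Theorem \ref{main2} is a symbolic version of the following classical result.

\begin{theorem}[Cowsik--Nori \cite{CN}, combined with \cite{Br}]\label{CNthm}
If $I$ is generically a complete intersection and $S/I^n$ is Cohen--Macaulay for infinitely many $n$, then $I$ is a complete intersection.
\end{theorem}

Its proof uses the analytic spread, and hence the finite generation of the Rees algebra, which can fail for symbolic powers. The Cohen--Macaulay property of symbolic powers has been studied for special classes. Huneke and Ulrich \cite{HU} treat licci ideals. For Stanley--Reisner ideals, all symbolic powers are Cohen--Macaulay exactly when the complex is a matroid \cite{MT,Va}; see \cite{LM} for recent work. Matroids also show that the hypothesis in codimension one cannot be dropped.

The main case of our proof is $r=2$ in characteristic $p$. If Theorem \ref{main2}(1) fails, then almost all sections of $I^n/I^{n+1}$ on the punctured spectrum come from $S$. On the other hand, all Frobenius pullbacks of the conormal bundle are free up to one fixed element. Combining these facts, we lift an approximate basis of such a pullback to the Frobenius power $I^{[q]}$. Its determinant turns out to lie outside $\fm^{[q]}$, and this forces $I$ to be a complete intersection.

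\medskip
\textbf{Organization.} Section 2 collects two lemmas on modules over a power series ring in two variables. In Section 3 we compare symbolic powers with sections on the punctured spectrum when $r=2$, and in Section 4 we prove the multiplicity bound in that case. Theorems \ref{main1} and \ref{main2} are proved in Section 5 and Theorem \ref{main3} in Section 6. Section 7 lists some questions.

\medskip
\textbf{Notations.} We write $\ell(M)$ for length, $e(M)$ for the multiplicity with respect to $\fm$, and $e(w;M)$ for the multiplicity with respect to a system of parameters $w$. For unmixed $I$, the ideal $I^{(n)}$ is the intersection of the primary components of $I^n$ at its minimal primes. In characteristic $p$, the letter $q$ denotes a power of $p$. We often use that a Noetherian local $\kk$-algebra is flat over the polynomial ring generated by a regular sequence. Consequently, intersections and colons of ideals generated by monomials in a regular sequence are computed as for variables.

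\section{Preliminaries on modules over a regular ring of dimension two}

Let $\kk$ be a field and $P=\kk[[z_1,z_2]]$, with maximal ideal $\fn$, fraction field $L$, $\fn$-adic valuation $\ord$ and punctured spectrum $U$. For a finitely generated $P$-module $M$ put
$$M_L=M\otimes_PL,\qquad M^*=\Hom_P(M,P),\qquad \Gamma M=H^0(U,\widetilde M).$$
We call $M$ a \emph{bundle} if it is locally free on $U$, that is, if its torsion has finite length. In that case $\Gamma M=M^{**}$ is free, and the outer terms of the exact sequence
$$0\to H^0_\fn(M)\to M\to\Gamma M\to H^1_\fn(M)\to0$$
have finite length. The functor $\Gamma$ is left exact, and $H^1_\fn(M)$ is Matlis dual to $\Ext^1_P(M,P)$.

\begin{lemma}\label{count}
Let $M$ be a $P$-module generated by $b$ elements. If $M$ is killed by $\fn^a$ and by a nonzero $g\in P$, then $\ell(M)\leq ab\ord(g)$.
\end{lemma}

\begin{proof}
The Hilbert function of the associated graded ring of $P/(g)$ is bounded by $\ord(g)$.
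\end{proof}

Let $M$ be a finite free $P$-module with a filtration $M=M^0\supseteq\dots\supseteq M^t=0$ whose quotients are torsion-free. Then each $M^k$ is reflexive, hence free. We define the \emph{defect} of the filtration by
$$\df(M)=\sum_k\ell\big(H^1_\fn(M^k/M^{k+1})\big).$$
The dual $M^*$ is filtered by the submodules $(M/M^k)^*$, again with torsion-free quotients.

\begin{lemma}\label{duality}
We have $\df(M^*)=\df(M)$.
\end{lemma}

\begin{proof}
We use induction on $t$. Put $N=M/M^1$ and consider
$$0\to N^*\to M^*\to (M^1)^*\to\Ext^1_P(N,P)\to0.$$
The graded piece $N^*$ of $M^*$ is free and contributes nothing to the defect. The other graded pieces come from the filtration that $(M^1)^*$ induces on its submodule $M^*/N^*$. They are therefore submodules of the graded pieces of $(M^1)^*$, and the colengths add up to $\ell(\Ext^1_P(N,P))=\ell(H^1_\fn(N))$. Passing to a submodule of finite colength in a torsion-free module increases the length of $H^1_\fn$ by that colength. Hence $\df(M^*)=\df((M^1)^*)+\ell(H^1_\fn(N))=\df(M)$.
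\end{proof}

\section{Sections of thickenings in dimension two}

In Sections 3 and 4 we take $S=P[[y_1,\dots,y_c]]$ with $c\geq1$, so that $d=c+2$, and we write $A=S/I$. Later we will reduce modulo a prime, so we need to record what our constants depend on.

\begin{defn}\label{bounded}
Let $K\geq1$ be an integer. The ideal $I$ is \emph{$K$-bounded} if $\dim A=2$, $\depth A>0$, and the following conditions hold.
\begin{enumerate}
\item[(a)] There are $c$-tuples $f^{(1)},\dots,f^{(K)}$ in $I$ and elements $\theta_i\in(f^{(i)}):I$ such that $\fm^K\subseteq(z,f^{(i)})$ for every $i$, and $\fm^K\subseteq(\theta_1,\dots,\theta_K)$.
\item[(b)] There are an element $\Delta\in P$ with $\ord\Delta\leq K$ and $\Delta\equiv\theta_1\bmod I$, an ideal $\fr$ with $\fr^K\subseteq I\subseteq\fr$, and elements $g_1,\dots,g_c\in\fr$ such that
\begin{equation}\label{euler}
\Delta u\equiv\sum_{i=1}^c g_i\frac{\partial u}{\partial y_i}\pmod{\fr^2}\qquad\text{for all }u\in\fr.
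\end{equation}
\end{enumerate}
\end{defn}

It is enough to check \eqref{euler} on generators of $\fr$. Recall also that if $S/\fa$ is finite over $P$, then by Weierstrass division $P[y]\to S/\fa$ is surjective and $\fa$ is generated by elements of $P[y]$.

\begin{lemma}\label{exist}
Suppose $\dim A=2$ and $\depth A>0$. If $I$ is $K$-bounded, then
\begin{enumerate}
\item $A$ is finite over $P$,
\item $I_\fp$ is generated by $c$ elements for every prime $\fp\neq\fm$,
\item $(A_L)_{\rm red}$ is \'etale over $L$.
\end{enumerate}
Conversely, if $\kk$ is infinite and these three conditions hold, then $I$ is $K$-bounded for some $K$.
\end{lemma}

\begin{proof}
Condition (a) gives (1) and (2). By the Jacobian criterion, the finite $L$-algebra $(S/\fr)_L$ is \'etale if and only if the differential
$$(\fr/\fr^2)_L\to\bigoplus_i(S/\fr)_L\,dy_i$$
has a left inverse. By \eqref{euler}, the map $dy_i\mapsto g_i/\Delta$ is one. Thus $(S/\fr)_L=(A_L)_{\rm red}$ is \'etale.

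For the converse, let $\fp\neq\fm$. A tuple $f$ of $c$ general $\kk$-linear combinations of generators of $I$ generates $I_\fp$, and $(z,f)$ is $\fm$-primary. So the sum of the ideals $(f):I$ over all $f$ with $(z,f)$ primary to $\fm$ contains a power of $\fm$. This gives (a). We add to the list a tuple $f^{(1)}$ that generates $I$ at all its minimal primes. Then $(f^{(1)}):I$ contains a unit of $A_L$, and hence an element $\theta_1$ congruent modulo $I$ to a nonzero element of $P$. Take $\fr=\sqrt I$. Clearing denominators and torsion in a left inverse of the differential gives \eqref{euler} for some $\Delta\neq0$. Finally, multiply $\theta_1$ and $(\Delta,g_1,\dots,g_c)$ by suitable nonzero elements of $P$ to get $\Delta\equiv\theta_1$, and take $K$ large.
\end{proof}

For the rest of this section $I$ is $K$-bounded. We write $f=f^{(1)}$, and we let $e\leq K^c$ be the rank of $A$ over $P$. \emph{The letter $C$ denotes positive constants that depend only on $c$ and $K$.} Thresholds such as ``$n\gg0$'' may depend on all the data.

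On $X=\Spec A\setminus\{\fm\}$ the ideal $I$ is locally generated by a regular sequence of length $c$. Hence $I$ is unmixed, $I^{(n)}$ is the saturation of $I^n$, and the modules $I^k/I^n$ are bundles. Put
$$G_k=I^k/I^{k+1},\qquad G=\bigoplus_{k\geq0}G_k,\qquad B_k=I^{(k)}/I^{(k+1)}\subseteq\Gamma G_k.$$
Then $G[1/\Delta]=A[1/\Delta][f]$ and $G_L=A_L[f]$ are polynomial rings, and $G_k$ has rank $e\binom{k+c-1}{c-1}$.

\begin{lemma}\label{annihilate}
For $n\geq1$ the ideal $\fm^{K^2n}$ kills $H^1_\fm(S/I^{(n)})$ and $\Gamma G_{n-1}/B_{n-1}$.
\end{lemma}

\begin{proof}
Multiplication by $\theta_i^n$ on $S/I^n$ factors through $S/(f^{(i)})^n$, which is Cohen--Macaulay of dimension two. So $\theta_i^n$ kills $H^1_\fm(S/I^n)=H^1_\fm(S/I^{(n)})$, and $\fm^{K^2n}\subseteq(\theta_1^n,\dots,\theta_K^n)$. The module $\Gamma G_{n-1}/B_{n-1}=H^1_\fm(B_{n-1})$ embeds in $H^1_\fm(S/I^{(n)})$.
\end{proof}

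Next we extend sections of $G_k$ to thicker neighborhoods. The order of the pole that is needed depends on $n-k$ and not on $k$.

\begin{lemma}\label{extend}
There is a nonzero $\Delta_1\in P$ such that, for all $0\leq k<n$, the cokernel of $\Gamma(I^k/I^n)\to\Gamma G_k$ is killed by $\Delta_1\Delta^{2K(n-k)}$.
\end{lemma}

\begin{proof}
We work inside $(S/I^n)_L$. Let $R$ be the $S$-subalgebra generated by $\Delta^{-2}\fr$, and let $\ft=\Delta^{-2}\fr R$, a nilpotent ideal of $R$. For a $c$-tuple $t$ in $\Delta\ft$, Taylor expansion defines a $P$-algebra map $S\to R$, $u\mapsto u(y+t)$.

We apply Newton's method. Suppose that $u(y+t)\in\Delta^2\ft^a$ for all $u\in\fr$; this holds for $t=0$ and $a=1$. Put $t'=t-g(y+t)/\Delta$. The entries of $t'-t$ lie in $\Delta\ft^a$. So for $u\in\fr$, Taylor's formula and \eqref{euler} give
$$u(y+t')\equiv\Delta^{-1}\Big(\Delta u-\sum_i g_i\frac{\partial u}{\partial y_i}\Big)(y+t)\equiv0\pmod{\Delta^2\ft^{2a}}.$$
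After finitely many steps we obtain a $P$-algebra map $\sigma\colon S\to R$ with $\sigma(\fr)=0$ and $\sigma(u)-u\in\Delta\ft$ for all $u\in S$.

Let $\Sigma\colon G_L=A_L[f]\to(S/I^n)_L$ be the $L$-algebra map that is induced by $\sigma$ on $A$ and sends $f_i$ to $f_i$. For $u\in I$ we can write $\Delta u=\sum a_if_i+w$ with $a_i\in S$ and $w=(\Delta-\theta_1)u\in I^2$. The class of $u$ in $G_1$ is therefore sent to
$$u-\frac w\Delta+\sum_i\frac{\sigma(a_i)-a_i}{\Delta}f_i\ \in\ IR.$$
It follows that $\Sigma(G_k)\subseteq I^kR=\sum_{i<K(n-k)}\Delta^{-2i}\fr^iI^k$. Thus
\begin{equation}\label{pole}
\Delta^{2K(n-k)}\Sigma(G_k)\ \text{ lies in the image of }I^k\text{ in }(S/I^n)_L.
\end{equation}

Composing $\Sigma$ with the projection $(I^k/I^n)_L\to(G_k)_L$ gives the identity if $A$ is reduced, and then we are done. In general, let $A'\subseteq A_L$ be the $L$-subalgebra that maps isomorphically onto $(A_L)_{\rm red}$. It is unique by Lemma \ref{exist}(3). The composite is the degree $k$ part of the ring retraction $\pi\colon A_L[f]\to A'[f]$, which does not depend on $n$. We have $\Sigma\pi=\Sigma$, because $\sigma$ kills $\fr$.

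Put $G'=\pi(G)$. Every $u\in G$ differs from $\pi(u)$ by a nilpotent element, so the subring of $G_L$ generated by $G$ and $G'$ is a finite $G'$-module. Since $A'$ is a product of fields, there are finitely many $b_\nu\in S$ and $A'$-linear maps $\lambda_\nu\colon A_L\to A'$ with $a=\sum_\nu b_\nu\lambda_\nu(a)$ for all $a\in A_L$. Extend $\lambda_\nu$ coefficientwise to $A'[f]$-linear maps $A_L[f]\to A'[f]=G'_L$. By the finiteness above, there is a nonzero $\Delta_1\in P$ with $\Delta_1\lambda_\nu(G)\subseteq G'$ for all $\nu$. By \eqref{pole}, the $P$-linear map
$$u\longmapsto\Delta^{2K(n-k)}\sum_\nu b_\nu\,\Sigma(\Delta_1\lambda_\nu(u))$$
sends $G_k$ into $I^k/I^n$ modulo its torsion, and it lifts multiplication by $\Delta_1\Delta^{2K(n-k)}$. The torsion has finite length, so applying $\Gamma$ proves the lemma.
\end{proof}

\begin{prop}\label{almost}
Let $0<\gamma\leq1$. Suppose that there are $n_0\geq1$ and $F_1,\dots,F_c\in I^{(n_0)}$ with
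\begin{equation}\label{hyp}
\ell(S/(z,F))\leq(e+\gamma)n_0^c.
\end{equation}
Then $\sum_{k<N}\ell(\Gamma G_k/B_k)\leq C\sqrt\gamma\,N^d$ for $N\gg0$.
\end{prop}

\begin{proof}
The $P$-module $S/I^{(n)}$ is torsion-free of rank $e\binom{n+c-1}{c}$. Let $a=\lceil n/n_0\rceil$. Since $(F)^a\subseteq I^{(n)}$ and $z,F$ is a regular sequence, its number of generators is at most
$$\ell\big(S/((z)+(F)^a)\big)=\binom{a+c-1}{c}\ell(S/(z,F))\leq(e+\gamma)\frac{n^c}{c!}+O(n^{c-1}).$$
So for $n\gg0$ its minimal resolution $0\to P^b\to P^{b'}\to S/I^{(n)}\to0$ has $b\leq2\gamma n^c$. The Matlis dual of $H^1_\fm(S/I^{(n)})$ is a quotient of $P^b$, and it is killed by $\fn^{K^2n}$ by Lemma \ref{annihilate}. Hence for $N\gg0$,
\begin{equation}\label{H1small}
\ell(H^1_\fm(S/I^{(n)}))\leq C\gamma N^d\qquad\text{for all }n\leq N.
\end{equation}

Divide $[0,N)$ into at most $2/\sqrt\gamma$ intervals $[n',n)$ of length at most $\sqrt\gamma N+1$. For $k$ in such an interval let $H_k$ be the image of $\Gamma(I^k/I^n)$ in $\Gamma G_k$. The inclusion $I^{(n')}/I^{(n)}\subseteq\Gamma(I^{n'}/I^n)$ is filtered, with graded pieces $B_k\subseteq H_k$. Therefore
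$$\sum_{k=n'}^{n-1}\ell(H_k/B_k)=\ell\big(H^1_\fm(I^{(n')}/I^{(n)})\big)\leq\ell(H^1_\fm(S/I^{(n)})).$$
Summing over the intervals and using \eqref{H1small}, we get $\sum_{k<N}\ell(H_k/B_k)\leq C\sqrt\gamma N^d$.

The module $\Gamma G_k/H_k$ is generated by at most $CN^{c-1}$ elements and is killed by $\fn^{K^2N}$. By Lemma \ref{extend}, for $N\gg0$ it is also killed by an element of order at most $C\sqrt\gamma N$. Lemma \ref{count} bounds its length by $C\sqrt\gamma N^{c+1}$. Summing over $k<N$ finishes the proof.
\end{proof}

\section{Multiplicities of thickenings in dimension two}

This section is devoted to the following uniform bound.

\begin{theorem}\label{gap}
For all $c$ and $K$ there is $\gamma=\gamma(c,K)>0$ with the following property. Let $\kk$ be any field, and let $I\subset S$ be a $K$-bounded ideal that is not a complete intersection. Then
$$\ell(S/(z,F))>(e+\gamma)n^c$$
for all $n\geq1$ and all $F_1,\dots,F_c\in I^{(n)}$, where $e$ is the rank of $S/I$ over $P$.
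\end{theorem}

We first assume that $\kk$ has characteristic $p>0$, and we keep the notation of Section 3. The scheme $X$ is finite over $U$, and we also write $\Gamma$ for global sections on $X$.

For a vector bundle $\cE$ on $X$ let $\cE^{(q)}\subseteq\Sym^q\cE$ be its pullback under the $q$-th power Frobenius, and put $T^{[q]}(\cE)=\Sym(\cE)/(\cE^{(q)})$. We say that $\cE$ is \emph{free up to} $a\in A$ if multiplication by $a$ on $\cE$ factors through a finite free module $\cO_X^b$. A surjection \emph{splits up to} $a$ if multiplication by $a$ on its target factors through it. The surjection $\Sym^k\cO_X^b\to T^{[q]}_k(\cO_X^b)$ is split by monomials. By functoriality,
\begin{equation}\label{split}
\text{if $\cE$ is free up to $a$, then }\Sym^k\cE\to T^{[q]}_k(\cE)\text{ splits up to }a^k.
\end{equation}

Let $\cN$ be the conormal bundle $I/I^2$ on $X$. Put $\cG=\Sym\cN$, so that $\Gamma\cG_k=\Gamma G_k$. Define $\cT$ and $\cJ$, which depend on $q$, by
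$$0\to\cJ\to\cG\to\cT=T^{[q]}(\cN)\to0.$$
At the points of $X$, the sheaf $\cT$ is the associated graded ring of $S/I^{[q]}$ for the $I$-adic filtration. It has rank $eq^c$ over $P$. Moreover $\cT_k=\cG_k$ for $k<q$, $\cT_k=0$ for $k>c(q-1)$, and $\cJ_q=\cN^{(q)}$.

The next lemma uses the classical averaging argument with the Noether different; compare \cite[Chapter 6]{Yo}.

\begin{lemma}\label{different}
There is a nonzero $\delta\in P$ such that $\cN^{(q)}$ is free up to $\delta$ for all $q\gg0$.
\end{lemma}

\begin{proof}
Let $A_0=A_{\rm red}$. Since $(A_0)_L$ is \'etale over $L$, a multiple of its separability idempotent gives an element $\sum a_i\otimes b_i\in A_0\otimes_PA_0$ that is killed by all $a\otimes1-1\otimes a$ and satisfies $\sum a_ib_i=\delta_0\in P\setminus\{0\}$. Let $\cE$ be any vector bundle on $X_{\rm red}$. Then $M=\Gamma\cE$ is free over $P$, so $A_0\otimes_PM$ is free over $A_0$. The map $M\to A_0\otimes_PM$, $u\mapsto\sum a_i\otimes b_iu$, is $A_0$-linear, and its composite with multiplication is $\delta_0$. Thus $\cE$ is free up to $\delta_0$.

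Choose $q_1$ such that the $q_1$-th power map of $A$ factors through $A_0$. For $q\geq q_1$, the bundle $\cN^{(q)}$ is pulled back along the resulting map $X\to X_{\rm red}$. So $\delta=\delta_0^{q_1}$ works.
\end{proof}

\begin{lemma}\label{truncate}
We have $\sum_k\ell\big(\coker(\Gamma\cG_k\to\Gamma\cT_k)\big)=o(q^d)$ as $q\to\infty$.
\end{lemma}

\begin{proof}
Multiplication by $\theta_i$ on $I/I^2$ factors through $(f^{(i)})/I(f^{(i)})\cong A^c$. By \eqref{split}, the $k$-th cokernel is killed by every $\theta_i^k$. So all the cokernels are killed by $\fn^{Cq}$.

Fix a power $q_0$ of $p$ to which Lemma \ref{different} applies, and let $\cG'=\Sym(\cN^{(q_0)})\subseteq\cG$. The monomials $f^\alpha$ with $0\leq\alpha_i<q_0$ define a graded map $\varphi\colon\bigoplus_\alpha\cG'\to\cG$ of finite locally free $\cG'$-modules. It becomes an isomorphism after inverting the nonzerodivisor $\Delta$. So there are an integer $N_0$ and a graded $\cG'$-linear map $\psi$ with $\varphi\psi=\Delta^{N_0}$. For $q\geq q_0$ we have
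$$\cT=\cG\otimes_{\cG'}T^{[q/q_0]}(\cN^{(q_0)}).$$
Apply $\psi$, then the splittings \eqref{split} for $\cN^{(q_0)}$ on each summand, and then $\varphi$. Only symmetric powers of $\cN^{(q_0)}$ of degree at most $cq/q_0$ occur, so $\cG_k\to\cT_k$ splits up to $\Delta^{N_0}\delta^{cq/q_0}$. By Lemma \ref{count}, the sum in the statement is at most
$$eq^c\cdot Cq\cdot\big(N_0K+(cq/q_0)\ord\delta\big).$$
Divide by $q^d$, let $q\to\infty$, and then let $q_0\to\infty$.
\end{proof}

We will detect complete intersections with the fundamental class. Let $\omega_q=\Ext^c_S(S/I^{[q]},S)$. A $c$-tuple $u$ in $I^{[q]}$ determines a map from the Koszul complex of $u$ to a free resolution of $S/I^{[q]}$, unique up to homotopy. Dualizing, we get maps $\omega_q\to S/(u)\to S/I^{[q]}$. We denote the composite by $\zeta\mapsto\langle u,\zeta\rangle$.

\begin{lemma}\label{pairing}
\begin{enumerate}
\item Suppose that $I$ is generated by $f_1,\dots,f_c$ at a point of $X$. Then at that point $\omega_q$ is free over $S/I^{[q]}$ on an element $\zeta_0$, and $\langle u,\zeta_0\rangle=\det(a_{ij})$ whenever $u_i=\sum_j a_{ij}f_j^q$.
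\item If $I$ is not a complete intersection, then all values $\langle u,\zeta\rangle$ lie in $\fm^{[q]}/I^{[q]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The construction commutes with flat base change, and (1) follows by using the Koszul resolution on $f_1^q,\dots,f_c^q$.

For (2), first let $q=1$. If $\langle u,\zeta\rangle$ is a unit, then $\omega_1\to S/(u)$ is surjective. Since $I$ kills $\omega_1$, this gives $I=(u)$, a contradiction. Now let $q$ be arbitrary. The Frobenius of $S$ is flat, so $S/I^{[q]}$ has positive depth. Hence (1) shows that the pairing is $S$-linear in each $u_i$. By flatness again, $\omega_q$ is generated by the Frobenius pullbacks of the elements of $\omega_1$. The values of the pairing therefore lie in the ideal generated by the $q$-th powers of its values for $q=1$.
\end{proof}

By part (1), $\omega_q/I\omega_q$ restricts on $X$ to the line bundle $\cL=(\det\cN^{(q)})^\vee$. Put
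$$\omega_q^k=\big(0:_{\omega_q}I^{c(q-1)+1-k}\big),\qquad \Omega_k=\omega_q^k/\omega_q^{k+1}.$$
For a regular sequence $f$ of length $c$ we have $(f)^{[q]}:(f)^{c(q-1)+1-k}=(f)^{[q]}+(f)^k$. So $\omega^k_q$ agrees with $I^k\omega_q$ at the points of $X$, and $\Gamma\Omega_k=\Gamma(\cL\otimes\cT_k)$. Finally, let
$$J_k\subseteq B_k\cap\Gamma\cJ_k$$
be the image of $I^{[q]}\cap I^{(k)}$ in $B_k$.

\begin{prop}\label{lifting}
The modules $\Omega_k$ are torsion-free. There is a constant $C_0$, depending only on $c$ and $K$, such that under the hypotheses of Proposition \ref{almost} we have, for $q\gg0$,
$$\sum_{k<2q}\ell(\Gamma\cJ_k/J_k)+\sum_{k<q}\ell\big(\Gamma(\cL\otimes\cG_k)/\Omega_k\big)\leq C_0\sqrt\gamma\,q^d.$$
\end{prop}

\begin{proof}
By Proposition \ref{almost} and Lemma \ref{truncate}, for $q\gg0$ we have
$$\beta:=\sum_k\ell\big(\coker(B_k\to\Gamma\cT_k)\big)\leq C\sqrt\gamma\,q^d.$$
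Filter the free $P$-module $M=\Gamma(S/I^{[q]})$ by $M^k=\Gamma((I^k+I^{[q]})/I^{[q]})$. Then $M^k/M^{k+1}$ is a submodule of $\Gamma\cT_k$ that contains the image of $B_k$. Hence $\df(M)\leq\beta$.

The $S$-modules $\omega_q$ and $M^*=\Hom_P(S/I^{[q]},P)$ are both Matlis dual to $H^2_\fm(S/I^{[q]})$, so they are isomorphic. Under this isomorphism $(M/M^k)^*$ is the annihilator of $I^k$. Thus the $\Omega_k$ are the graded pieces of the dual filtration, and in particular they are torsion-free. By Lemma \ref{duality}, the second sum in the statement is at most $\df(M^*)\leq\beta$.

Since $S/I^{[q]}$ has positive depth, it embeds in $M$. Let $Q^k\subseteq M^k$ be the image of $I^{(k)}$. It has finite colength, and $Q^k/Q^{k+1}=B_k/J_k$. The map $\rho_k\colon Q^k/Q^{k+1}\to M^k/M^{k+1}$ has kernel $(B_k\cap\Gamma\cJ_k)/J_k$. The snake lemma gives
$$0\to\ker\rho_k\to M^{k+1}/Q^{k+1}\to M^k/Q^k\to\coker\rho_k\to0.$$
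We have $M^k=0$ for large $k$, so adding lengths gives $\sum_k\ell(\ker\rho_k)\leq\sum_k\ell(\coker\rho_k)\leq\beta$. Therefore the first sum is at most $\beta+\sum_{k<2q}\ell(\Gamma G_k/B_k)$. Another application of Proposition \ref{almost} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap} in positive characteristic]
Put $\eta=1/(2K(K+3)(c+1))$, and choose $0<\gamma\leq1$ with $C_0\sqrt\gamma<\eta^d/c!$. This $\gamma$ depends only on $c$ and $K$. Suppose that \eqref{hyp} holds. Let $q$ be large and put $s=\lfloor\eta q\rfloor$.

\emph{Step 1: an approximate basis.} Extend $\ord$ to one of the residue fields of $A_L$. This gives a function $v\colon A_L\to\mathbb Q\cup\{\infty\}$ that is nonnegative on $A$. Taking the $c$-th exterior power of the factorization in Lemma \ref{different}, we see that $\delta^c$ is a sum of elements
$$b=\xi(x_1\wedge\dots\wedge x_c),\qquad x_i\in\Gamma\cN^{(q)},\quad\xi\in\Gamma\cL.$$
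Fix one of them with $v(b)\leq c\ord\delta$.

\emph{Step 2: a common multiplier.} For $0\leq k\leq s$ let $W_k\subseteq G_k$ be the $\kk$-span of the elements $z_1^{i}z_2^{i'}f^\alpha$ with $0\leq i,i'\leq s$ and $|\alpha|=k$. These elements are linearly independent in $A_L[f]$, so
$$\sum_{k=0}^s\dim W_k=(s+1)^2\binom{s+c}{c}\geq\frac{(\eta q)^d}{c!}>C_0\sqrt\gamma\,q^d.$$
Shrinking $\gamma$ by the factor $c^2$ at the outset, we may assume that the left side exceeds $cC_0\sqrt\gamma\,q^d$. By Proposition \ref{lifting}, for some $k\leq s$ the linear map
$$W_k\to(\Gamma\cJ_{q+k}/J_{q+k})^{\oplus c}\oplus\Gamma(\cL\otimes\cG_k)/\Omega_k,\qquad h\mapsto(hx_1,\dots,hx_c,h\xi),$$
has a nonzero element $h$ in its kernel. Choose $u_i\in I^{[q]}\cap I^{(q+k)}$ with class $hx_i$, and $\zeta\in\omega_q^k$ with class $h\xi$. Let $w\in S$ represent $\langle u,\zeta\rangle$. By Lemma \ref{pairing}(2), $w\in\fm^{[q]}$.

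\emph{Step 3: the initial form of $w$.} Put $t=(c+1)k<q$. We claim that $w\in I^{(t)}$ and that its class in $(G_t)_L$ is $h^{c+1}b$. This can be checked at the minimal primes of $I$, where $I=(f)$. Write $x_i=\sum_jx_{ij}f_j^q$ and $\xi=x_0\zeta_0$ there, so that $b=x_0\det(x_{ij})$. Since $(f)^{[q]}\cap(f)^{q+k}=(f)^{[q]}(f)^k$, we can write $u_i=\sum_ja_{ij}f_j^q$ with $a_{ij}\in I^k$. The forms $f_j^q$ have no syzygies with coefficients of degree $k<q$, so the class of $a_{ij}$ in $G_k$ is $hx_{ij}$. Likewise $\zeta=a_0\zeta_0$, where $a_0\in I^k$ has class $hx_0$. By Lemma \ref{pairing}(1), $w\equiv a_0\det(a_{ij})$ modulo $I^{[q]}\subseteq I^{t+1}$. This proves the claim.

\emph{Step 4: the contradiction.} We have $\theta_1^tI^t\subseteq(f)^t$, and $(f)^t$ is saturated, so $\theta_1^tw\in(f)^t$. Put $a=\lfloor q/K\rfloor\geq t$. Since $w\in\fm^q\subseteq(z,f)^a$ and $z,f$ is a regular sequence,
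$$\theta_1^tw\in(f)^t\cap(z,f)^a\subseteq(z)^{a-t}(f)^t+(f)^{t+1}.$$
So every coefficient of the polynomial $\Delta^th^{c+1}b\in A_L[f]$ has value at least $a-t$ under $v$. On the other hand, the lexicographically leading coefficient of $h$ is a nonzero element of $P$ of order at most $2s$. Hence
$$a-t\leq Kt+2(c+1)s+c\ord\delta.$$
As $t\leq(c+1)s$, this gives
$$\lfloor q/K\rfloor\leq(K+3)(c+1)s+c\ord\delta\leq\frac{q}{2K}+c\ord\delta,$$
which is false for $q\gg0$.
\end{proof}

We pass to characteristic zero by the method of Peskine and Szpiro \cite{PS}. It uses two results.

\begin{theorem}\label{approx}
\begin{enumerate}
\item \textup{(\cite[Theorem 1.10]{Ar})} A solution in $P$ of a finite system of polynomial equations over $\kk[z]$ can be approximated to any $\fn$-adic order by a solution in the henselization of $\kk[z]_{(z)}$.
\item \textup{(\cite[Lemma 3.1 and Theorem 3.2]{CdJ}; see also \cite{Ei})} Let $\fa$ be a proper ideal of a Noetherian local ring, and consider a finite free resolution of a module $M$. Every complex that is congruent to it modulo a sufficiently high power of $\fa$ is a resolution of a module $M'$ with $\operatorname{gr}_\fa M'\cong\operatorname{gr}_\fa M$.
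\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{gap} in characteristic zero]
We use the constant $\gamma(c,K)$ found above, which does not depend on $p$. Given a counterexample $I,n,F$, we construct one in positive characteristic with the same $c$, $K$, $e$, $n$ and $\ell(S/(z,F))$.

The quotients of $S$ by $I$, $\fr$, $(f^{(i)})$ and $(F)$ are finite over $P$. So we may choose generators of these ideals in $P[y]$, using $c$ generators for each of $(f^{(i)})$ and $(F)$. Changing $\theta_i$ modulo $(f^{(i)})^{K+1}$ and $g_i$ modulo $\fr^2$, we may take these elements in $P[y]$ too. The inclusion $\fm^K\subseteq(\theta_1,\dots,\theta_K)$ survives by Nakayama's lemma. Since $S$ is faithfully flat over $S_0=P[y]_{(z,y)}$, we may also choose a minimal free resolution of $S/I$ whose matrices have entries in $P[y]$. We use the entries of its first matrix as the generators of $I$.

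Consider the containments and congruences in Definition \ref{bounded}, together with $\fm^NF_i\subseteq I^n$ and $\fm^N\subseteq(z,F)$ for a suitable $N$. They hold in $S_0$ by faithful flatness. Each is witnessed by finitely many identities in $P[y]$, after clearing denominators congruent to $1$ modulo $(z,y)$. Add the identities saying that the matrices form a complex. Comparing coefficients of monomials in $y$, we obtain a finite system of polynomial equations over $\kk[z]$ satisfied by finitely many elements of $P$. The derivatives in \eqref{euler} are linear in these elements.

Approximate this solution to high order by Theorem \ref{approx}(1). The order of $\Delta$ and the ideal $(z,F)$ do not change. By Theorem \ref{approx}(2) with $\fa=\fn S$, the new complex is a minimal resolution and $\operatorname{gr}_\fn(S/I)$ does not change. So the new quotient has the same dimension, depth and rank over $P$, and the new ideal still needs more than $c$ generators. We have obtained a counterexample whose coefficients lie in an \'etale neighborhood of the origin of $\mathbb A^2_\kk$.

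The neighborhood, its origin and all the identities descend to a finitely generated $\mathbb Z$-subalgebra $D$ of $\kk$. After localizing $D$, the complex is exact on a neighborhood of the section $z=y=0$, and a coefficient of the lowest form of $\Delta$ is a unit. By generic freeness we may also assume that the cokernel of the complex, its $(z)$-adic associated graded module, and $D[y]/((y)^N+(F|_{z=0}))$ are free over $D$. Now reduce modulo a maximal ideal of $D$ and complete at the origin. The identities, the minimal resolution, $\ord\Delta$, the rank $e$ and $\ell(S/(z,F))$ are all preserved. This is a counterexample over a finite field, which is impossible.
\end{proof}

\section{Multiplicities of thickenings in arbitrary dimension}

We return to an arbitrary $d$-dimensional regular local ring $S$ containing a field, with $A=S/I$ and $r=\dim A$.

\begin{theorem}\label{symbolic}
Let $I$ be unmixed of height $c$ and a complete intersection in codimension one, but not a complete intersection. Then there are $\gamma,\gamma'>0$ such that
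\begin{enumerate}
\item $e(S/(F))\geq(e(A)+\gamma)n^c$ for all $n\geq1$ and all regular sequences $F_1,\dots,F_c$ in $I^{(n)}$;
\item $\sum_{j=1}^{r-1}\ell(H^j_\fm(S/\fa))\geq\gamma'n^d$ for all $n\gg0$ and all ideals $I^n\subseteq\fa\subseteq I^{(n)}$.
\end{enumerate}
\end{theorem}

Recall that an ideal $I$ of height $c$ is unmixed if and only if
\begin{equation}\label{unmixed}
\operatorname{codim}\Ext^i_S(A,S)\geq i+1\qquad\text{for all }i>c.
\end{equation}
Also, the locus $Z$ where $I$ needs more than $c$ generators is defined by a Fitting ideal. So the hypotheses of the theorem survive completion and extension of the coefficient field, and these operations preserve lengths and multiplicities. We may therefore assume that $S=\kk[[x_1,\dots,x_d]]$ with $\kk$ algebraically closed and uncountable. A \emph{very general} choice will mean a choice outside countably many proper closed subsets.

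We need a standard lemma and two known inequalities.

\begin{lemma}\label{hyperplane}
Suppose that $I$ is unmixed, that $r\geq3$, and that $x\in\fm$ is a nonzerodivisor on $A$. If $(A/xA)/H^0_\fm(A/xA)$ is a complete intersection ring, then so is $A$.
\end{lemma}

\begin{proof}
We have $H^1_\fm(A/xA)=0$, so $x$ acts surjectively on $H^1_\fm(A)$. This module has finite length by \eqref{unmixed}, so it is zero. Hence $H^0_\fm(A/xA)=0$. Thus $A/xA$ is a complete intersection, and so is $A$.
\end{proof}

\begin{theorem}\label{known}
\begin{enumerate}
\item \textup{(Lech \cite{Le})} If $\fa$ has finite colength in a regular local ring $R$ of dimension $c$, then the multiplicity of the ideal $\fa$ is at most $c!\,\ell(R/\fa)$.
\item \textup{(see \cite[Section 1]{Tr})} Let $M$ be a finitely generated $S$-module of dimension $r\geq 1$ such that $H^j_\fm(M)$ has finite length for all $j<r$. Then $M$ is equidimensional and is Cohen--Macaulay on the punctured spectrum. For every system of parameters $w$,
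$$\ell(M/wM)\leq e(w;M)+\sum_{j<r}\binom{r-1}{j}\ell(H^j_\fm(M)).$$
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{symbolic}]
(1) Let $I$ be unmixed and a complete intersection in codimension one. Suppose that for every $i\geq1$ there is a regular sequence $F^{(i)}$ of length $c$ in some $I^{(n_i)}$ with
$$e(S/(F^{(i)}))\leq(e(A)+1/i)\,n_i^c.$$
We show by induction on $r$ that $I$ is a complete intersection. For $r\leq1$ this is part of the hypothesis.

Let $r=2$. Choose very general linear coordinates $z_1,z_2,y_1,\dots,y_c$. Then $(z)$ is a reduction of $\fm$ modulo $I$ and modulo each $(F^{(i)})$. So $A$ is finite of rank $e(A)$ over $P=\kk[[z]]$, and $\ell(S/(z,F^{(i)}))=e(S/(F^{(i)}))$.

We claim that $(A_L)_{\rm red}$ is \'etale over $L$. This is clear in characteristic zero. In characteristic $p$, let $E$ be the residue field at a minimal prime of $I$. Since $[E:E^p]=p^2$, the space $\Omega_{E/\kk}$ has dimension two, and it is spanned by the $dx_i$. For general $z$ the forms $dz_1,dz_2$ are a basis, so $\Omega_{E/L}=0$. This proves the claim. By Lemma \ref{exist}, $I$ is $K$-bounded for some $K$. Taking $1/i<\gamma(c,K)$ in Theorem \ref{gap} shows that $I$ is a complete intersection.

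Let $r\geq3$. There are only finitely many primes $\fp$ with $\depth A_\fp=1<\dim A_\fp$, since by \eqref{unmixed} each is a minimal prime of $\Ext_S^{\operatorname{ht}\fp-1}(A,S)$. Choose a very general linear form $x$. It avoids these primes and the minimal primes of $I$ and of $Z$, apart from $\fm$. It is also a nonzerodivisor on each $S/(F^{(i)})$ and preserves its multiplicity.

Let $S'=S/(x)$ and let $I'$ be the saturation of $IS'$. By the choice of $x$, the ideal $I'$ is unmixed of height $c$, and it is a complete intersection outside a set of dimension at most $r-3$. The minimal primes of $I'$ have height $c+1$ in $S$, so $I^{(n)}$ and $I^n$ agree there. Hence $F^{(i)}$ maps to a regular sequence in $I'^{(n_i)}$. Since $e(S'/I')=e(A/xA)\geq e(A)$, the induction hypothesis shows that $I'$ is a complete intersection. By Lemma \ref{hyperplane}, so is $I$.

(2) Note that $r\geq2$ and $c\geq1$. We may replace $\fa$ by its saturation, so that $M=S/\fa$ has $H^0_\fm(M)=0$. Let $\Lambda$ be the sum to be estimated, and assume that it is finite. Fix $K$ such that $\fm^K\subseteq I+(z)$ for a general $r$-tuple $z$ of linear forms. For such $z$, choose $F_1,\dots,F_c\in\fa$ that generate a reduction of $\fa$ in $S/(z)$. By Lech's inequality and (1),
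\begin{equation}\label{lech}
c!\,\ell(M/zM)\geq\ell(S/(z,F))\geq e(S/(F))\geq(e(A)+\gamma)n^c.
\end{equation}

We now restrict to a union of many general linear spaces, a device that appears in \cite{dFKL}. Let $m\geq1$. Choose general linear forms $z_{ik}$ for $1\leq i\leq r$ and $1\leq k\leq m$, and put $w_i=\prod_kz_{ik}$. For $\alpha\in\{1,\dots,m\}^r$ put
$$z_\alpha=(z_{1\alpha_1},\dots,z_{r\alpha_r}),\qquad M_\alpha=M/z_\alpha M,\qquad u_\alpha=\prod_i\prod_{k\neq\alpha_i}z_{ik}.$$
The element $u_\alpha$ kills $M_{\alpha'}$ for $\alpha'\neq\alpha$. So the image of $M/wM\to\bigoplus_\alpha M_\alpha$ contains $\bigoplus_\alpha u_\alpha M_\alpha$. If $z'$ is a linear factor of $u_\alpha$, then $M_\alpha/z'M_\alpha$ is a quotient of a regular local ring of dimension $c-1$ and is killed by $\fm^{Kn}$. Hence $\ell(M_\alpha/u_\alpha M_\alpha)\leq rm(Kn)^{c-1}$. Together with \eqref{lech}, this gives
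$$\ell(M/wM)\geq m^r\Big((e(A)+\gamma)\frac{n^c}{c!}-rm(Kn)^{c-1}\Big).$$
On the other hand, $e(w;M)=\sum_\alpha e(z_\alpha;M)=m^re(A)\binom{n+c-1}{c}$. So Theorem \ref{known}(2) yields
$$2^r\Lambda\geq m^r\Big(\gamma\frac{n^c}{c!}-rm(Kn)^{c-1}-O(n^{c-1})\Big),$$
where the error term depends only on $c$ and $e(A)$. Taking $m=\lceil\gamma n/(2\,c!\,rK^{c-1})\rceil$ gives $\Lambda\geq\gamma'n^{r+c}$ for $n\gg0$, with $\gamma'>0$ independent of $n$ and $\fa$.
\end{proof}

\begin{theorem}\label{ordinary}
Suppose that $I$ is generically a complete intersection, $\depth A>0$ and $r\geq2$. Then the following are equivalent.
\begin{enumerate}
\item $I$ is a complete intersection.
\item $\epsilon^j_+(I)=0$ for all $0<j<r$.
\item $\liminf_{n\to\infty}n^{-d}\sum_{j=1}^{r-1}\ell(H^j_\fm(S/I^n))=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. Assume (3). Then the sum is finite for infinitely many $n$. For these $n$, Theorem \ref{known}(2) shows that $S/I^n$ is equidimensional and Cohen--Macaulay on the punctured spectrum. By Theorem \ref{CNthm}, $I_\fp$ is a complete intersection for every prime $\fp\neq\fm$ containing $I$. Since $\depth A>0$ and $r\geq2$, the ideal $I$ is unmixed and a complete intersection in codimension one. Now Theorem \ref{symbolic}(2) with $\fa=I^n$ gives (1).
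\end{proof}

The following examples show that the hypotheses are needed.

\begin{example}
The ideal $(x_1,x_2)^2$ has Cohen--Macaulay powers but is not generically a complete intersection. The ideal $(x_1x_2,x_1x_3,x_2x_3)$, in any number $d\geq3$ of variables, is radical and has Cohen--Macaulay symbolic powers. It fails to be a complete intersection in codimension one.
\end{example}

\begin{example}
Let $R$ be the ring of invariants of $\mathbb C[[x_1,x_2,x_3]]$ under $x\mapsto-x$, and let $I$ be the contraction of $(x_1)$ to $R$. Then $I$ is locally principal on the punctured spectrum and is not principal. Every $R/I^{(n)}$ is a direct summand of $\mathbb C[[x]]/(x_1^n)$, and so is Cohen--Macaulay. Thus Theorem \ref{symbolic} fails over singular rings.
\end{example}

\begin{example}
For the maximal minors of a generic $a\times2$ matrix over $\mathbb C$ with $a\geq3$, we have $r=a+1$. In the range $0<j<r$, only $j=3$ contributes \cite{Ke,Li}. So one cannot expect every term of the sum in Theorem \ref{ordinary} to be large.
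\end{example}

\section{Degrees of smooth projective varieties}

Let $Y\subsetneq\PP^N_{\mathbb C}$ be a smooth irreducible variety of positive dimension and codimension $c$, with hyperplane class $H$ and normal bundle $N_Y$. The \emph{normalized slope} of a torsion-free sheaf $\cE$ on $Y$ is
$$\frac{c_1(\cE)\cdot H^{\dim Y-1}}{\operatorname{rank}(\cE)\deg Y}.$$
Let $a_1,\dots,a_c$ be the normalized slopes of the quotients in the Harder--Narasimhan filtration of $N_Y$, each repeated according to its rank. Since $N_Y(-1)$ is globally generated, every $a_i$ is at least $1$.

\begin{theorem}\label{degree}
We have $\deg Y\geq a_1\cdots a_c$, with equality if and only if $Y$ is a complete intersection.
\end{theorem}

\begin{remark}
Suppose that $2\dim Y\geq N$ and $N_Y\cong\bigoplus\cO_Y(a_i)$. The self-intersection formula $c_c(N_Y)=(\deg Y)H^c$ gives $\deg Y=a_1\cdots a_c$, so $Y$ is a complete intersection. This is a criterion of Faltings \cite{Fa}. Theorem \ref{degree} needs neither the splitting nor the bound on the codimension.
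\end{remark}

\begin{proof}[Proof of Theorem \ref{degree}]
For a complete intersection the $a_i$ are the degrees of the equations, and equality holds.

First let $Y$ be a curve, so that $N=c+1$. Let $I\subset S=\mathbb C[x_0,\dots,x_N]$ be its ideal, and put $B_k=I^{(k)}/I^{(k+1)}$. In characteristic zero, tensor products and symmetric powers of semistable bundles are semistable. So $(\Sym^kN_Y^\vee)(t)$ has a filtration with semistable quotients whose ordinary slopes, counted with rank, are $(t-\alpha\cdot a)\deg Y$ for $\alpha\in\mathbb N^c$ with $|\alpha|=k$. A semistable bundle of slope $\mu$ has no sections if $\mu<0$. Twisting down by $\lfloor\mu\rfloor+1$ points shows that otherwise $h^0$ is at most $\mu+1$ times the rank. Hence for $t\geq0$,
\begin{align*}
\binom{t+N}{N}=\sum_k\dim(B_k)_t&\leq\sum_kh^0\big((\Sym^kN_Y^\vee)(t)\big)\\
&\leq\sum_{\alpha\cdot a\leq t}\big((t-\alpha\cdot a)\deg Y+1\big)=\frac{\deg Y}{a_1\cdots a_c}\cdot\frac{t^N}{N!}+O(t^{N-1}).
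\end{align*}
This proves the inequality.

Suppose that equality holds. The difference between the two sides of the first inequality is $\sum_k\dim H^1_\fm(B_k)_t$. This sum is now $O(t^{N-1})$, and it is zero for $t<0$. It bounds $\dim H^1_\fm(S/I^{(n)})_t=\dim H^1_\fm(S/I^n)_t$ for every $n$. The regularity of $I^n$ is $O(n)$ by \cite{CHT}, so $\ell(H^1_\fm(S/I^n))=O(n^N)$. Since $\dim S=N+1$, Theorem \ref{ordinary} shows that $I$ is a complete intersection.

Now let $m=\dim Y\geq2$. Let $Y'$ be the intersection of $Y$ with $m-1$ general hypersurfaces of a large degree $b$. By Flenner's restriction theorem \cite[Theorem 7.1.1]{HL}, the Harder--Narasimhan quotients of $N_Y$ remain semistable on the smooth curve $Y'$. We have $N_{Y'}=N_Y|_{Y'}\oplus\cO_{Y'}(b)^{m-1}$, whose normalized slopes are $a_1,\dots,a_c,b,\dots,b$. Since $\deg Y'=b^{m-1}\deg Y$, the inequality for $Y'$ gives the inequality for $Y$. In the case of equality $Y'$ is a complete intersection. Applying Lemma \ref{hyperplane} at the vertex of the cone $m-1$ times, we conclude that $Y$ is one too.
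\end{proof}

\section{Open questions}

Our proof uses the Frobenius, and it controls the sum of the lengths and not the individual terms. The constants it produces depend on the ideal. This leaves the following questions.

\begin{question}
\begin{enumerate}
\item Do Theorems \ref{main1} and \ref{main2} hold for regular local rings of mixed characteristic?
\item Let $I$ define a smooth projective variety that is not a complete intersection. Is there a geometric description of the least $j>0$ with $\epsilon^j_+(I)>0$?
\end{enumerate}
\end{question}

\begin{question}
Let $I$ be as in Theorem \ref{symbolic}.
\begin{enumerate}
\item Can $\gamma$ be chosen to depend only on the height $c$?
\item Is there an integer $n_0$, depending only on $c$, such that $S/I^{(n)}$ is not Cohen--Macaulay for any $n\geq n_0$?
\end{enumerate}
\end{question}

\end{document}
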